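\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question-nn}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\E}{\mathsf{E}}

\begin{document}
\title{On the cancellation law for Borel equidecomposability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We answer a question of Wagon by showing that the cancellation law fails for Borel
  equidecomposability in locally compact groups, and already on the real line.  For every
  \( n \ge 2 \) there are bounded Borel sets \( A, B \subseteq \R \) such that \( k \) copies of
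  \( A \) are Borel equidecomposable with \( k \) copies of \( B \) precisely when \( n \) divides
  \( k \).  In abelian groups no other pattern of failure is possible.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Let a group \( G \) act by Borel automorphisms on a standard Borel space \( \Omega \).  Two Borel
sets are Borel equidecomposable if one of them can be cut into finitely many Borel pieces which,
after being moved by elements of \( G \), form a partition of the other.  In order to speak of
several copies of a set, one works in \( \Omega \times \N \).

\begin{definition}
  A \emph{figure} is a Borel subset of \( \Omega \times \N \) with finite projection onto \( \N \).
  Figures \( P \) and \( Q \) are \emph{Borel equidecomposable}, in symbols \( P \sim Q \), if there
  are a Borel bijection \( \psi : P \to Q \) and a finite set \( \Phi \subseteq G \) such that
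  \[ \psi(z,j) = (z',j') \implies z' = f(z) \textrm{ for some } f \in \Phi. \]
  For a Borel set \( A \subseteq \Omega \) we put \( kA = A \times \{0, \ldots, k-1\} \), and we
  identify \( A \) with \( 1A \).  The \emph{Borel cancellation law} holds for the action if
  \( kA \sim kB \) implies \( A \sim B \) for all Borel \( A, B \subseteq \Omega \) and all
  \( k \ge 1 \).
\end{definition}

When no action is mentioned, a Polish group is understood to act on itself by left translations.

If the pieces are allowed to be arbitrary sets, cancellation is always possible.  This classical
fact \cite{Konig} underlies the usual proof of Tarski's theorem on invariant measures (see
\cite{Wagon, TW}).

\begin{theorem}[D.~K\H{o}nig]
  \label{thm:konig}
  Every \( k \)-regular bipartite multigraph, \( 1 \le k < \infty \), has a perfect matching.
  Consequently, the cancellation law with arbitrary pieces holds for every group action.
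\end{theorem}

The proof relies on the axiom of choice and gives no control over the pieces.  S.~Wagon
\cite{Wagon} asked whether the law survives when the pieces are taken from an invariant algebra of
sets, and singled out the following case.

\begin{question-nn}
  Does the cancellation law hold for Borel equidecomposability in a locally compact group?
\end{question-nn}

For general algebras and actions the law fails, as was shown by R.~J.~Gardner and M.~Laczkovich
\cite{GL} and by J.~K.~Truss \cite{Truss}.  Laczkovich \cite{Lacz91} proved that it may fail even
when the acting group is abelian.  Regular bipartite Borel graphs without Borel perfect matchings
were found by Laczkovich \cite{Lacz88} in degree two, by A.~Marks \cite{Marks} in all degrees, and by
C.~Conley, S.~Jackson, Marks, B.~Seward, and R.~Tucker-Drob \cite{CJMST} among hyperfinite graphs.
Marks and S.~Unger \cite[Section 5]{MU} turned the first of these graphs into a Borel action of a
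free group with two Borel sets that are equidecomposable, but not with Baire measurable pieces.

In constructions of this kind one is free to choose the algebra or the action.  The question above
prescribes both: all Borel sets and all translations are available.  As far as we know, it has
remained open even for the line and for the circle.

\subsection{Main results}
\label{sec:main-results}

Two obstacles stand between a graph without a Borel matching and a counterexample inside a group.
First, the graph has to be drawn using finitely many translations, and long translations may connect
parts of the drawing that are far apart in the graph.  Second, uncountably many other translations
relate different components of the drawing to each other.  We overcome the first obstacle by
replacing edges with long paths that keep away from one another.  For the second, we draw continuum
many copies of the graph in such a way that each of the other translations affects at most two
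copies.

\begin{theorem}[see Theorem \ref{thm:failure} and Corollary \ref{cor:polish}]
  \label{thm:intro-failure}
  Let \( G \) be a Polish group that has a non-discrete finitely generated abelian subgroup.  For
  every \( n \ge 2 \) there are Borel sets \( A, B \subseteq G \) such that for all \( k \ge 1 \)
  \[ kA \sim kB \iff n \textrm{ divides } k. \]
\end{theorem}

This applies to \( \R \), to the circle, and to every locally compact Polish group that is not
totally disconnected.  The same conclusion holds, with bounded \( A \) and \( B \), for the full
isometry groups of Euclidean spaces, spheres, and hyperbolic spaces (Corollary \ref{cor:geometry}).

Our second result says that for abelian groups these examples exhaust the ways in which the law can
fail.

\begin{theorem}[see Theorem \ref{thm:gcd}]
  \label{thm:intro-gcd}
  Let \( G \) act by Borel automorphisms on \( \Omega \), and suppose that all finitely generated
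  subgroups of \( G \) have subexponential growth.  For any Borel \( A, B \subseteq \Omega \), the
  set \( \{ k \ge 1 : kA \sim kB \} \) is either empty or consists of all the multiples of a single
  integer.
\end{theorem}

Section \ref{sec:forests} prepares the graph, Section \ref{sec:drawing} draws it in a group, and
Section \ref{sec:failure} proves Theorem \ref{thm:intro-failure}.  Theorem \ref{thm:intro-gcd} is
proved in Section \ref{sec:gcd}.  In the last section we determine which abelian Polish groups,
compact metrizable groups, and Lie groups satisfy the Borel cancellation law.

\section{Hyperfinite forests}
\label{sec:forests}

A Borel equivalence relation is \emph{hyperfinite} if it is an increasing union of Borel equivalence
relations with finite classes.  A Borel graph is hyperfinite if its connectedness relation is.  The
Luzin--Novikov theorem and other standard facts from \cite{Kechris} are used without further mention.

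We need the following hyperfinite version of the main lemma of \cite{Marks}.  It is contained in
\cite[Proposition 1.2 and Lemma 1.3]{CJMST}, and its proof uses Borel determinacy.

\begin{theorem}[Conley--Jackson--Marks--Seward--Tucker-Drob]
  \label{thm:cjmst}
  Let \( K_{0} \) and \( K_{1} \) be countably infinite groups.  There is a free Borel action of
  \( K_{0} * K_{1} \) on a standard Borel space \( Y \), with a hyperfinite orbit equivalence
  relation, such that every Borel subset of \( Y \) either contains a \( K_{0} \)-orbit or is
  disjoint from some \( K_{1} \)-orbit.
\end{theorem}

By a \emph{forest} we mean an acyclic Borel graph with a vertex set \( X \), an edge set \( Y \), and
a Borel bipartition \( X = X_{0} \sqcup X_{1} \).  The endpoints of \( e \in Y \) are denoted by
\( e^{0} \in X_{0} \) and \( e^{1} \in X_{1} \).  A \emph{\( k \)-weighting} is a function
\( \omega : Y \to \Z \) such that \( \sum_{e \ni x} \omega(e) = k \) for all \( x \in X \).  Weights
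may be negative and need not be bounded.

\begin{lemma}
  \label{lem:no-weighting}
  For every \( n \ge 2 \) there is a hyperfinite \( n \)-regular forest \( T_{n} \) that admits no
  Borel \( k \)-weighting unless \( n \) divides \( k \).
\end{lemma}

\begin{proof}
  Apply Theorem \ref{thm:cjmst} to \( K_{0} = K_{1} = \Z \times \Z/n\Z \), and let \( X_{j} \) be the
  space of orbits in \( Y \) of the torsion subgroup of \( K_{j} \).  View each \( e \in Y \) as an
  edge between the two orbits that contain it.  Since \( \Z/n\Z * \Z/n\Z \) acts freely, this is an
  \( n \)-regular forest.  To see that it is hyperfinite, choose an edge at each vertex in a Borel
  way, pull back along this finite-to-one map the finite equivalence relations that exhaust the
  orbit equivalence relation on \( Y \), and intersect them with the connectedness relation.

  Suppose that \( \omega \) is a Borel \( k \)-weighting and that \( k/n \) is not an integer.  Each
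  vertex then has an edge of weight greater than \( k/n \) and an edge of weight less than \( k/n \).
  Thus \( \{ e : \omega(e) > k/n \} \) contains no \( K_{0} \)-orbit and meets every
  \( K_{1} \)-orbit, which is impossible.
\end{proof}

Fix \( n \ge 2 \).  Until the end of Section \ref{sec:failure}, \( X \) and \( Y \) denote the
vertices and the edges of the forest \( T_{n} \times 2^{\N} \), the disjoint union of continuum many
copies of \( T_{n} \).  It is again hyperfinite.  We write \( t(x) \in 2^{\N} \) for the index of the
copy that contains \( x \).  Our first step is to assemble the forest one edge at a time.

\begin{lemma}
  \label{lem:one-edge}
  There is a Borel map \( \tau : Y \to \{1, 2, \ldots\} \) such that for every \( m \) each component
  of the graph \( \{ e : \tau(e) \le m \} \) is finite and has at most one edge with
  \( \tau(e) = m \).
\end{lemma}

\begin{proof}
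  Write the connectedness relation as an increasing union of finite Borel equivalence relations
  \( \E_{l} \).  Let \( l(e) \) be the least \( l \) for which the endpoints of \( e \) are
  \( \E_{l} \)-equivalent.  Order the edges by the value of \( l(e) \), breaking ties by a Borel
  linear order, and denote the resulting order by \( \preceq \).  Let \( \tau(e) \) be the number of
  edges \( e' \preceq e \) that lie within the \( \E_{l(e)} \)-class of the endpoints of \( e \).

  Let \( D \) be a finite connected set of edges and let \( f \) be its \( \preceq \)-greatest
  element.  All of \( D \) lies within one \( \E_{l(f)} \)-class, so \( \tau(f) \ge |D| \).  If
  \( e \in D \) and \( e \ne f \), then every edge counted by \( \tau(e) \) is counted by
  \( \tau(f) \), whereas \( f \) is counted only by the latter.  Hence \( \tau(e) < \tau(f) \).  Both
  assertions follow.
\end{proof}

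Let \( \F_{m} \) be the connectedness relation on \( X \) of the graph
\( \{ e : \tau(e) \le m \} \).  Its classes are finite subtrees, \( \F_{0} \) is the equality
relation, and \( \bigcup_{m} \F_{m} \) is the connectedness relation of the forest.  The next lemma is
a variant of the coding used by R.~Dougherty, Jackson, and A.~S.~Kechris \cite{DJK} to embed
hyperfinite relations into \( \E_{0} \).

\begin{lemma}
  \label{lem:labels}
  There are Borel maps \( \lambda_{m} : X \to \N \), \( m \in \N \), such that
  \begin{enumerate}[(i)]
  \item\label{item:increasing} the ranges of the maps \( \lambda_{m} \) are pairwise disjoint, and
    \( \lambda_{0}(x) < \lambda_{1}(x) < \cdots \) for all \( x \);
  \item\label{item:tail} \( x \mathrel{\F_{m}} y \) if and only if
    \( \lambda_{l}(x) = \lambda_{l}(y) \) for all \( l \ge m \);
  \item\label{item:copies} if \( t(x) \ne t(y) \), then \( \lambda_{m}(x) \ne \lambda_{m}(y) \) for
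    all sufficiently large \( m \).
  \end{enumerate}
\end{lemma}

\begin{proof}
  Identify \( X \) with a Borel subset of \( 2^{\N} \).  Set \( N_{m}(x) = m + N \), where \( N \) is
  least such that distinct points of \( [x]_{\F_{m+1}} \) have distinct initial segments of length
  \( N \).  The sequence \( N_{m}(x) \) is strictly increasing in \( m \).  Consider the triple
  \[ \Bigl( m,\ t(x)|_{m},\ \bigl\{ y|_{N_{m}(x)} : y \in [x]_{\F_{m}} \bigr\} \Bigr). \]
  Only finitely many such triples involve strings of a given length in the last coordinate.  We may
  therefore enumerate all the triples in the order of non-decreasing length, and let
  \( \lambda_{m}(x) \) be the number of the triple above.  Items \eqref{item:increasing} and
  \eqref{item:copies} are clear, as is the forward implication in \eqref{item:tail}.

  Suppose that \( \lambda_{l}(x) = \lambda_{l}(y) \) for all \( l \ge m \), and put
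  \( N_{l} = N_{l}(x) = N_{l}(y) \).  For each \( l \ge m \) there is \( y_{l} \in [y]_{\F_{l}} \)
  with \( y_{l}|_{N_{l}} = x|_{N_{l}} \).  The points \( y_{l} \) and \( y_{l+1} \) belong to
  \( [y]_{\F_{l+1}} \) and agree on the first \( N_{l} \) digits, so they are equal.  Since
  \( N_{l} \to \infty \), we get \( x = y_{m} \in [y]_{\F_{m}} \).
\end{proof}

\section{Drawing a forest in a group}
\label{sec:drawing}

In this section \( H \) is an abelian Polish group with a non-discrete finitely generated subgroup.
We fix a complete invariant metric on \( H \) and write \( \|z\| \) for the distance from \( z \) to
\( 0 \).

\begin{lemma}
  \label{lem:generators}
  There are a non-discrete subgroup \( \Gamma_{0} \cong \Z^{d} \) of \( H \) and elements
  \( a, b, c \in H \) of infinite order such that the sum \( \Gamma_{0} + \Z a + \Z b + \Z c \) is
  direct.
\end{lemma}

\begin{proof}
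  A finitely generated abelian group has a free abelian subgroup of finite index, and a finite
  extension of a discrete subgroup is discrete.  This gives \( \Gamma_{0} \).  Let \( H_{0} \) be its
  closure.  For \( m \ge 1 \), the closed subgroup \( \{ z \in H_{0} : mz = 0 \} \) meets
  \( \Gamma_{0} \) only in \( 0 \).  So it is not open, and is therefore nowhere dense in
  \( H_{0} \).  By the Baire category theorem, for any countable subgroup \( \Delta \le H_{0} \) there
  is \( z \in H_{0} \) with \( mz \notin \Delta \) for all \( m \ge 1 \).  Apply this three times.
\end{proof}

Put
\[ \Gamma_{1} = \Gamma_{0} \oplus \Z a \oplus \Z b \quad \textrm{and} \quad
  \Gamma = \Gamma_{1} \oplus \Z c. \]
Fix a basis of \( \Gamma_{0} \), extend it by \( a, b, c \), and let \( |\gamma| \) denote the
\( \ell^{1} \)-norm of \( \gamma \in \Gamma \) in this basis.

\begin{lemma}
  \label{lem:lacunary}
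  There are \( p_{i} \in \Gamma_{0} \), \( i \in \N \), with \( \sum_{i} \|p_{i}\| < \infty \) such
  that for \( s_{i} = \sum_{j < i} |p_{j}| \) one has
  \begin{enumerate}[(i)]
  \item\label{item:large} \( |p_{i}| > i + 3 s_{i} \);
  \item\label{item:independent} if \( \epsilon_{i} \in \{0, \pm 1, \pm 2\} \) and
    \( \sum_{i} \epsilon_{i} p_{i} \in \Gamma \), then \( \epsilon_{i} = 0 \) for all but finitely
    many \( i \).
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let \( \Gamma = \{\gamma_{0}, \gamma_{1}, \ldots\} \).  Once \( p_{0}, \ldots, p_{i} \) are chosen,
  let \( \delta_{i} \in (0,1] \) be a lower bound for the non-zero numbers of the form
  \[ \Bigl\| \gamma_{j} - \sum_{l \le i} \epsilon_{l} p_{l} \Bigr\|, \qquad j \le i,\
    \epsilon_{l} \in \{0, \pm 1, \pm 2\}. \]
  Every neighborhood of \( 0 \) contains infinitely many elements of \( \Gamma_{0} \).  We can thus
  choose each \( p_{m} \) to satisfy \eqref{item:large} and \( \|p_{m}\| < 2^{-m-1} \delta_{i} \) for
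  all \( i < m \).  If \( \sum_{l} \epsilon_{l} p_{l} = \gamma_{j} \), then for every \( i \ge j \)
  the partial sum \( \sum_{l \le i} \epsilon_{l} p_{l} \) is at distance less than \( \delta_{i} \)
  from \( \gamma_{j} \), and so it equals \( \gamma_{j} \).  Since \( \Gamma_{0} \) is torsion free,
  \( \epsilon_{i} = 0 \) for \( i > j \).
\end{proof}

The position of a vertex \( x \in X \) is defined to be
\[ \theta(x) = \sum_{m \in \N} p_{\lambda_{m}(x)} \in H. \]
In other words, at stage \( m \) each \( \F_{m} \)-class is shifted as a whole by a small element of
\( \Gamma_{0} \).  Summable shifts of finite classes are used in a similar way in
\cite[Section 2]{Slutsky} to make the distances within a cross section of a flow rational.

If \( x \) and \( y \) are in the same component of the forest, then
\( \theta(x) - \theta(y) \in \Gamma_{0} \).  Conversely, by Lemma
\ref{lem:lacunary}\eqref{item:independent} and Lemma \ref{lem:labels},
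\begin{equation}
  \label{eq:components}
  \theta(x) - \theta(y) \in \Gamma \implies x \textrm{ and } y \textrm{ are in the same component}.
\end{equation}

\begin{lemma}
  \label{lem:distances}
  Let \( x \) and \( y \) be in the same component, let \( m \in \N \), and put
  \( i = \lambda_{m}(x) \).
  \begin{enumerate}[(i)]
  \item\label{item:near} If \( x \mathrel{\F_{m}} y \), then \( |\theta(x) - \theta(y)| \le s_{i} \).
  \item\label{item:far} Otherwise, \( |\theta(x) - \theta(y)| > i + 2 s_{i} \ge m \).
  \end{enumerate}
\end{lemma}

\begin{proof}
  The difference \( \theta(x) - \theta(y) \) is a finite sum of distinct terms \( \pm p_{j} \).  In
  the first case all of them have \( j < i \).  In the second case, let \( l \ge m \) be the largest
  index with \( \lambda_{l}(x) \ne \lambda_{l}(y) \), and let \( j \ge i \) be the greater of these
  two numbers.  Then \( \pm p_{j} \) is the last term of the sum, whence
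  \( |\theta(x) - \theta(y)| \ge |p_{j}| - s_{j} > j + 2s_{j} \ge i + 2s_{i} \).
\end{proof}

In particular, \( \theta \) is injective.  We now draw the edges.  For \( e \in Y \) put
\[ i(e) = \lambda_{\tau(e)}(e^{0}) = \lambda_{\tau(e)}(e^{1}) \quad \textrm{and} \quad
  h(e) = 2^{i(e)}. \]
Note that \( i(e) \) determines \( \tau(e) \).  With \( h = h(e) \), let \( P_{e} \subseteq H \) be the
path that runs through the points
\[ \theta(e^{0}),\quad \theta(e^{0}) + ha,\quad \theta(e^{0}) + ha + hb,\quad
  \theta(e^{1}) + ha + hb,\quad \theta(e^{1}) + ha,\quad \theta(e^{1}) \]
in steps of \( \ell^{1} \)-norm one, taking a shortest route from each of them to the next.  For the
middle part, fix in advance a shortest path from \( 0 \) to each element of \( \Gamma_{0} \).  The
path \( P_{e} \) is simple.  Its first two segments form the \emph{leg} over \( e^{0} \), its last two
segments form the leg over \( e^{1} \), and the remaining points form the \emph{bridge}.

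Let \( W = \{ (e,z) : e \in Y,\ z \in P_{e} \} \) be the disjoint union of these paths, and let
\( V = X \sqcup W \).  Extend \( \theta \) to \( V \) by \( \theta(e,z) = z \).  Define
\( \pi : V \to X \) to be the identity on \( X \), to send the leg over \( e^{1} \) to \( e^{1} \),
and to send the rest of the path of \( e \) to \( e^{0} \).  The map \( \pi \) is Borel and has finite
fibers.  For every \( v \in V \) we can write
\begin{equation}
  \label{eq:coordinates}
  \theta(v) = \theta(\pi(v)) + g(v) + \alpha(v) a + \beta(v) b, \qquad g(v) \in \Gamma_{0},\quad
  \alpha(v), \beta(v) \in \N.
\end{equation}
Here \( g(v) = 0 \) unless \( v \) is on a bridge.  On the bridge of \( e \) one has
\( |g(v)| \le s_{i(e)} \), by Lemma \ref{lem:distances}\eqref{item:near}, and
\( \alpha(v) = \beta(v) = h(e) \).  Also, if \( \beta(v) > 0 \), then \( v \) is on the path of some
edge \( e \) and \( \alpha(v) = h(e) \).  From \eqref{eq:components} and \eqref{eq:coordinates} we
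see that \( \theta(v) - \theta(v') \in \Gamma \) holds only when \( \pi(v) \) and \( \pi(v') \) are in
the same component, and that in this case \( \theta(v) - \theta(v') \in \Gamma_{1} \).

The main property of the drawing is that bounded jumps create only bounded shortcuts.

\begin{lemma}[Separation Lemma]
  \label{lem:separation}
  Let \( R \in \N \) and \( M = R + 2 s_{R} \).  If \( v, v' \in V \) satisfy
  \( \theta(v) - \theta(v') \in \Gamma \) and \( |\theta(v) - \theta(v')| \le R \), then either \( v \)
  and \( v' \) are on the path of the same edge, or \( \pi(v) \mathrel{\F_{M}} \pi(v') \).
\end{lemma}

\begin{proof}
  The vertices \( x = \pi(v) \) and \( x' = \pi(v') \) are in the same component, and by
  \eqref{eq:coordinates}
  \[ |\theta(x) - \theta(x')| \le R + |g(v)| + |g(v')|, \quad |\alpha(v) - \alpha(v')| \le R, \quad
    |\beta(v) - \beta(v')| \le R. \]
  Suppose first that neither point is on the bridge of an edge \( e \) with \( i(e) > R \).  Then
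  \( |g(v)|, |g(v')| \le s_{R} \), so \( |\theta(x) - \theta(x')| \le M \), and
  \( x \mathrel{\F_{M}} x' \) by Lemma \ref{lem:distances}\eqref{item:far}.

  Suppose now that \( v \), say, is on the bridge of \( e \) and that \( i = i(e) > R \).  Then
  \( h(e) = 2^{i} > 2R \).  Since \( \beta(v') \ge h(e) - R > 0 \), the point \( v' \) is on the path
  of an edge \( e' \) with \( h(e') = \alpha(v') \).  The numbers \( h(e) \) and \( h(e') \) are
  powers of two that differ by less than \( h(e)/2 \), so they are equal.  Hence \( i(e') = i \), and
  \( \tau(e') = \tau(e) =: m \).  Now
  \[ |\theta(x) - \theta(x')| \le R + 2s_{i} < i + 2s_{i} \quad \textrm{and} \quad
    i = \lambda_{m}(x), \]
  so \( x \mathrel{\F_{m}} x' \) by Lemma \ref{lem:distances}\eqref{item:far}.  Thus \( e \) and
  \( e' \) belong to the same component of \( \{ f : \tau(f) \le m \} \), and Lemma
  \ref{lem:one-edge} gives \( e = e' \).
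\end{proof}

Taking \( R = 0 \), we see that points of \( V \) with the same image under \( \theta \) have the same
image under \( \pi \).  Since the paths are simple and the forest is \( n \)-regular, each fiber of
\( \theta \) has at most \( n + 1 \) points.  Choose a Borel map
\( \kappa : V \to \{0, \ldots, n\} \) that is injective on these fibers, and set
\[ \iota(v) = \theta(v) + \kappa(v) c. \]
The Borel map \( \iota : V \to H \) is injective.  Indeed, if \( \iota(v) = \iota(v') \), then
\( \theta(v) - \theta(v') \) lies in \( \Z c \subseteq \Gamma \), hence in
\( \Gamma_{1} \cap \Z c = \{0\} \), and so \( \kappa(v) = \kappa(v') \) as well.

\section{Failure of cancellation}
\label{sec:failure}

For the geometric applications we allow reflections and countably many exceptional points in the
negative half of the following theorem.

\begin{theorem}
  \label{thm:failure}
  Let \( H \) be an abelian Polish group with a non-discrete finitely generated subgroup, and let
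  \( n \ge 2 \).  There are Borel sets \( A, B \subseteq H \) with the following properties.
  \begin{enumerate}[(i)]
  \item\label{item:positive} \( nA \sim nB \) by translations.
  \item\label{item:negative} Suppose that a cocountable subset of \( kA \) is Borel equidecomposable
    with a cocountable subset of \( kB \) by maps of the form \( z \mapsto q \pm z \), \( q \in H \).
    Then \( n \) divides \( k \).
  \end{enumerate}
\end{theorem}

\begin{proof}
  In the notation of Section \ref{sec:drawing}, let
  \[ A = \iota(X_{0} \sqcup W) \quad \textrm{and} \quad B = \iota(X_{1} \sqcup W). \]
  These sets are Borel, because \( \iota \) is a Borel injection.  We describe maps between copies of
  \( A \) and \( B \) in terms of the corresponding points of \( V \).

  \eqref{item:positive} For each vertex, assign its \( n \) copies to its \( n \) edges in a Borel
  way.  Given an edge \( e \), let \( w_{0}, \ldots, w_{L} \in W \) be the points of its path, listed
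  from \( e^{0} \) to \( e^{1} \).  Send the copy of \( e^{0} \) assigned to \( e \) to
  \( (w_{0},0) \), send \( (w_{j},0) \) to \( (w_{j+1},0) \) for \( j < L \), and send
  \( (w_{L},0) \) to the copy of \( e^{1} \) assigned to \( e \).  Leave the other \( n-1 \) copies of
  \( W \) in place.  This is a Borel bijection from \( nA \) onto \( nB \), and it moves each point by
  an element of \( \Gamma \) of \( \ell^{1} \)-norm at most \( n+1 \).

  \eqref{item:negative} Let \( \psi \) be an equidecomposition as in the statement, and let \( \Phi \)
  be the finite set of maps that it uses.  An equality \( \psi(v,j) = (v',j') \) will be called a
  \emph{move from \( \pi(v) \) to \( \pi(v') \)}.  We first find a copy of \( T_{n} \) on which only
  translations from \( \Gamma \) are used.

  Let \( f(z) = q + \sigma z \), \( \sigma = \pm 1 \), be an element of \( \Phi \) that is not a
  translation by an element of \( \Gamma \).  Suppose that \( f \) realizes a move from \( x \) to
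  \( x' \) and a move from \( y \) to \( y' \).  Since \( \iota(v) \) and \( \theta(\pi(v)) \) are
  congruent modulo \( \Gamma \),
  \[ \theta(x') - \sigma \theta(x) \equiv q \equiv \theta(y') - \sigma \theta(y) \pmod{\Gamma}. \]
  Write \( \Lambda(x) = \{ \lambda_{m}(x) : m \in \N \} \).  By Lemma
  \ref{lem:lacunary}\eqref{item:independent}, the functions
  \[ \mathbf{1}_{\Lambda(x')} - \sigma \mathbf{1}_{\Lambda(x)} \quad \textrm{and} \quad
    \mathbf{1}_{\Lambda(y')} - \sigma \mathbf{1}_{\Lambda(y)} \]
  agree outside a finite set.  The support of the second function contains infinitely many elements
  of each of the sets \( \Lambda(y) \) and \( \Lambda(y') \).  This is obvious if \( \sigma = -1 \).
  If \( \sigma = 1 \), it holds because \( q \notin \Gamma \) forces
  \( \lambda_{m}(y) \ne \lambda_{m}(y') \) for infinitely many \( m \).  Thus each of
  \( \Lambda(y) \) and \( \Lambda(y') \) has infinite intersection with
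  \( \Lambda(x) \cup \Lambda(x') \).  Items \eqref{item:increasing} and \eqref{item:copies} of Lemma
  \ref{lem:labels} now give
  \[ t(y), t(y') \in \{ t(x), t(x') \}. \]
  So the moves realized by \( f \) involve at most two copies of \( T_{n} \).

  There are uncountably many copies.  We may therefore fix a copy \( T \) which is not involved in a
  move realized by any such \( f \), and such that no exceptional point of \( kA \) or \( kB \) lies
  over \( T \).  Every move that starts or ends in \( T \) is a translation by one of finitely many
  elements of \( \Gamma \).  Such a move stays within one component of \( T \), and there is
  \( R \in \N \) such that all of them satisfy \( |\theta(v) - \theta(v')| \le R \).  Let \( M \) be as
  in the Separation Lemma.

  We now count the moves that cross a given edge, as is done for moves of bounded length in
  \cite[Section 3]{CJMST}.  Route each move from \( x \) to \( x' \) along the unique path from \( x \)
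  to \( x' \) in \( T \).  We claim that any edge \( e \) of \( T \) is traversed by finitely many
  routes.  Consider a move \( \psi(v,j) = (v',j') \) whose route uses \( e \).  If \( v \) and
  \( v' \) are on the path of the same edge, this edge must be \( e \).  Otherwise
  \( \pi(v) \mathrel{\F_{M}} \pi(v') \) by Lemma \ref{lem:separation}.  Since \( \F_{M} \)-classes
  are subtrees, the class of \( \pi(v) \) then contains \( e^{0} \).  In both cases
  \( \pi(v) \in [e^{0}]_{\F_{M}} \cup \{e^{1}\} \), which leaves finitely many possibilities for
  \( v \).  This proves the claim.

  Let \( \omega(e) \) be the number of routes that traverse \( e \) from \( e^{0} \) to \( e^{1} \)
  minus the number of those that traverse it in the opposite direction.  This is a Borel integer
  valued function on the edges of \( T \).  The net flow out of a vertex \( x \) is the number of
  moves that start at \( x \) minus the number of moves that end there, that is,
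  \[ k\, \bigl| \pi^{-1}(x) \cap (X_{0} \sqcup W) \bigr| -
    k\, \bigl| \pi^{-1}(x) \cap (X_{1} \sqcup W) \bigr| =
    \begin{cases}
      k & \textrm{if } x \in X_{0},\\
      -k & \textrm{if } x \in X_{1}.
    \end{cases}
  \]
  In both cases \( \sum_{e \ni x} \omega(e) = k \).  So \( \omega \) is a Borel \( k \)-weighting of a
  copy of \( T_{n} \), and \( n \) divides \( k \) by Lemma \ref{lem:no-weighting}.
\end{proof}

\begin{corollary}
  \label{cor:polish}
  Let \( G \) be a Polish group with a non-discrete finitely generated abelian subgroup.  For every
  \( n \ge 2 \) there are Borel sets \( A, B \subseteq G \) such that \( kA \sim kB \) if and only if
  \( n \) divides \( k \).  The hypothesis holds for every locally compact Polish group that is not
  totally disconnected.
\end{corollary}

\begin{proof}
  Apply Theorem \ref{thm:failure} to the closure \( H \) of the given subgroup.  A left translation
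  that sends a point of \( A \) to a point of \( B \) is a translation by an element of \( H \), which
  gives the first assertion.

  A locally compact group that is not totally disconnected admits a non-trivial continuous
  homomorphism \( \phi : \R \to G \) (see \cite{MZ}).  The group \( \phi(\Z + \sqrt{2}\,\Z) \) is dense
  in the non-trivial connected group \( \phi(\R) \), so it is not discrete.
\end{proof}

\begin{corollary}
  \label{cor:geometry}
  Let \( \Omega \) be a Euclidean space, a sphere, or a real hyperbolic space of dimension at least
  one, with the action of its full isometry group.  For every \( n \ge 2 \) there are bounded Borel
  sets \( A, B \subseteq \Omega \) such that \( kA \sim kB \) if and only if \( n \) divides \( k \).
\end{corollary}

\begin{proof}
  Take \( A, B \subseteq \R/\Z \) from Theorem \ref{thm:failure} and fix a complete geodesic
  \( \ell \) in \( \Omega \).  On a sphere, identify \( \ell \) with \( \R/\Z \).  In the other cases,
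  identify \( \ell \) with \( \R \) and lift \( A \) and \( B \) to \( [0,1) \); a rotation of
  \( \R/\Z \) then becomes a translation on each of two intervals.  Translations of \( \ell \) extend
  to isometries of \( \Omega \), so \( nA \sim nB \).

  Suppose that \( kA \sim kB \).  An isometry that does not preserve \( \ell \) sends at most two
  points of \( \ell \) into \( \ell \).  After discarding finitely many points, we may therefore
  assume that all the isometries used preserve \( \ell \).  They induce maps \( z \mapsto q \pm z \) of
  \( \R/\Z \), and Theorem \ref{thm:failure}\eqref{item:negative} applies.
\end{proof}

\section{A weak cancellation law}
\label{sec:gcd}

Let \( G \) act by Borel automorphisms on \( \Omega \).  The \( \sim \)-classes of figures, called
\emph{types}, form a commutative monoid under disjoint union.  We write \( \mathbf{p} \le \mathbf{q} \)
when \( \mathbf{p} + \mathbf{r} = \mathbf{q} \) for some type \( \mathbf{r} \).  The first lemma holds
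for all groups.  It says that a common summand can be made arbitrarily small.

\begin{lemma}[Thinning Lemma]
  \label{lem:thinning}
  If \( \mathbf{p} + \mathbf{r} = \mathbf{q} + \mathbf{r} \), then for every \( L \ge 1 \) there is a
  type \( \mathbf{r}' \) such that \( L \mathbf{r}' \le \mathbf{r} \) and
  \( \mathbf{p} + \mathbf{r}' = \mathbf{q} + \mathbf{r}' \).
\end{lemma}

\begin{proof}
  Represent the three types by disjoint figures \( P, Q, C \), and let
  \( \psi : P \sqcup C \to Q \sqcup C \) be an equidecomposition.  Let \( Q_{\infty} \) be the set of
  \( y \in Q \) such that \( \psi^{-j}(y) \) is defined and lies in \( C \) for all \( j \ge 1 \).  Put
  \[ C' = \bigcup_{j \ge 1} \Bigl( \bigl( C \cap \psi^{jL}(P) \bigr) \cup \psi^{-jL}(Q_{\infty})
    \Bigr), \]
  where the iterates are applied wherever they are defined.  Thus \( C' \) marks every \( L \)th
  point of \( C \) on each trajectory that starts in \( P \), and on each trajectory that ends in
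  \( Q \) and has no starting point.  The sets \( \psi^{-j}(C') \), \( 0 \le j < L \), are pairwise
  disjoint subsets of \( C \).  Send each point of \( P \sqcup C' \) to the next point of
  \( Q \sqcup C' \) on its trajectory.  This map is a Borel bijection onto \( Q \sqcup C' \), and it
  takes at most \( L \) steps of \( \psi \).  So the type of \( C' \) is as required.
\end{proof}

The second lemma is a Borel form of the comparison property.  Its proof is the familiar argument with
short augmenting paths (see \cite{EL, LN}, and \cite{DZ} for clopen sets and groups of subexponential
growth).  We use the result of G.~Elek and G.~Lippner \cite[Proposition 1.1]{EL} that for every
\( l \) a Borel graph of bounded degree has a Borel matching with no augmenting path of length at most
\( l \).

\begin{lemma}
  \label{lem:comparison}
  Suppose that all finitely generated subgroups of \( G \) have subexponential growth.  If
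  \( 2N \mathbf{p} \le N \mathbf{q} \) for some \( N \ge 1 \), then \( \mathbf{p} \le \mathbf{q} \).
\end{lemma}

\begin{proof}
  Let \( P \) and \( Q \) be disjoint figures of the given types, and fix an equidecomposition of
  \( 2N \) copies of \( P \) with a subset of \( N \) copies of \( Q \).  Join \( x \in P \) to
  \( y \in Q \) if a copy of \( x \) is sent to a copy of \( y \).  This is a Borel graph of bounded
  degree in which every finite \( S \subseteq P \) has at least \( 2|S| \) neighbors.  By the growth
  assumption, there is \( r \) such that all its balls of radius \( 2r \) have fewer than \( 2^{r} \)
  vertices.  Take a Borel matching with no augmenting path of length at most \( 2r \).

  Suppose that \( x \in P \) is unmatched.  Let \( S_{j} \) be the set of points of \( P \) that can be
  reached from \( x \) by an alternating path of length at most \( 2j \).  For \( j < r \), every
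  neighbor of \( S_{j} \) is matched, and its partner belongs to \( S_{j+1} \).  Hence
  \( |S_{j+1}| \ge 2|S_{j}| \) and \( |S_{r}| \ge 2^{r} \), a contradiction.  So the matching covers
  \( P \), and \( \mathbf{p} \le \mathbf{q} \).
\end{proof}

\begin{theorem}
  \label{thm:gcd}
  Suppose that all finitely generated subgroups of \( G \) have subexponential growth.
  \begin{enumerate}[(i)]
  \item\label{item:separative} If \( \mathbf{p} + \mathbf{r} = \mathbf{q} + \mathbf{r} \), where
    \( \mathbf{r} \le N \mathbf{p} \) and \( \mathbf{r} \le N \mathbf{q} \) for some \( N \ge 1 \),
    then \( \mathbf{p} = \mathbf{q} \).
  \item\label{item:multiples} For any Borel \( A, B \subseteq \Omega \), the set
    \( \{ k \ge 1 : kA \sim kB \} \) is either empty or consists of all the multiples of its least
    element.
  \end{enumerate}
\end{theorem}

\begin{proof}
  \eqref{item:separative} The Thinning Lemma with \( L = 2N \) gives \( \mathbf{r}_{1} \) such that
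  \( \mathbf{p} + \mathbf{r}_{1} = \mathbf{q} + \mathbf{r}_{1} \) and
  \( 2N \mathbf{r}_{1} \le \mathbf{r} \).  By Lemma \ref{lem:comparison} we can write
  \( \mathbf{p} = \mathbf{p}_{1} + \mathbf{r}_{1} \) and
  \( \mathbf{q} = \mathbf{q}_{1} + \mathbf{r}_{1} \), so that
  \[ \mathbf{p}_{1} + 2\mathbf{r}_{1} = \mathbf{q}_{1} + 2\mathbf{r}_{1}. \]
  Apply the Thinning Lemma to this equation with \( L = 4 \).  We get \( \mathbf{r}_{2} \) such that
  \( \mathbf{p}_{1} + \mathbf{r}_{2} = \mathbf{q}_{1} + \mathbf{r}_{2} \) and
  \( 4 \mathbf{r}_{2} \le 2 \mathbf{r}_{1} \).  Lemma \ref{lem:comparison} gives
  \( \mathbf{r}_{2} \le \mathbf{r}_{1} \), and therefore
  \( \mathbf{p}_{1} + \mathbf{r}_{1} = \mathbf{q}_{1} + \mathbf{r}_{1} \), as required.

  \eqref{item:multiples} Let \( \mathbf{a} \) and \( \mathbf{b} \) be the types of \( A \) and \( B \).
  The set in question is closed under addition, so it suffices to show that together with
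  \( k > l \) it contains \( k - l \).  Put \( \mathbf{r} = l\mathbf{a} = l\mathbf{b} \).  Then
  \( (k-l)\mathbf{a} + \mathbf{r} = (k-l)\mathbf{b} + \mathbf{r} \), and item
  \eqref{item:separative} applies with \( N = l \).
\end{proof}

Combined with Section \ref{sec:failure}, this gives a complete list of the sets
\( \{ k \ge 1 : kA \sim kB \} \) for translations of \( \R^{d} \), and for all isometries of the line
or of the circle.  They are the empty set and the sets \( \{n, 2n, 3n, \ldots\} \), \( n \ge 1 \).

\section{Groups that satisfy the cancellation law}
\label{sec:positive}

We conclude with a converse to Corollary \ref{cor:polish} for several classes of groups.

\begin{proposition}
  \label{prop:discrete}
  If all finitely generated subgroups of a Polish group \( G \) are discrete, then the Borel
  cancellation law holds in \( G \).
\end{proposition}

\begin{proof}
  Let \( kA \sim kB \) be witnessed by a finite set \( \Phi \subseteq G \), and let \( \Delta \) be the
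  group it generates.  Being discrete, \( \Delta \) is closed, so its right cosets admit a Borel
  transversal \( D \) (see \cite[12.17]{Kechris}).  For \( g \in D \), consider the bijections
  \( A \cap \Delta g \to B \cap \Delta g \) that move every point by an element of \( \Phi \).  Such
  bijections exist by Theorem \ref{thm:konig}.  Code each of them by the function that assigns to
  \( \delta \in \Delta \) the element of \( \Phi \) applied at \( \delta g \), or a symbol \( * \) if
  \( \delta g \notin A \).  The set of pairs consisting of \( g \in D \) and a code for \( g \) is a
  Borel subset of \( D \times (\Phi \sqcup \{*\})^{\Delta} \) with non-empty compact sections.  It has
  a Borel uniformization (see \cite[18.18]{Kechris}), which yields \( A \sim B \).
\end{proof}

\begin{corollary}
  \label{cor:classification}
  The Borel cancellation law holds
  \begin{enumerate}[(i)]
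  \item in an abelian Polish group if and only if all its finitely generated subgroups are discrete;
  \item in a second countable Lie group if and only if it is discrete;
  \item in a compact metrizable group if and only if all its elements have finite order.
  \end{enumerate}
\end{corollary}

\begin{proof}
  The first two items follow from Corollary \ref{cor:polish} and Proposition \ref{prop:discrete}.  An
  infinite cyclic subgroup of a compact group is not discrete, so the law fails if there is an
  element of infinite order.  If there is none, then all finitely generated subgroups are finite by a
  theorem of E.~Zelmanov \cite{Zelmanov}, and Proposition \ref{prop:discrete} applies.
\end{proof}

We do not know whether the converse of Proposition \ref{prop:discrete} holds for all Polish groups.
The case left undecided is that of a group which has a non-discrete finitely generated subgroup, but
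no abelian one.

\end{document}
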